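\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\BB}{\mathbb B}
\newcommand{\BT}{\mathbb B^{\rm top}}
\newcommand{\Btop}{B^{\rm top}}
\newcommand{\MM}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
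\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\SH}{{\rm SH}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Sm}{{\rm Sm}}
\newcommand{\Stk}{{\rm Stk}}
\newcommand{\Sig}{\Sigma^{\infty}_+}
\newcommand{\Sgl}{\Sigma_{\rm gl}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\pc}{^{\wedge}_p}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Stable maps between classifying spaces are motivic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct an exact functor from spectra to $p$-complete motivic spectra over $\C$ which is a section of Betti realization. For every linear algebraic group $G$, it sends the topological classifying space of $G(\C)$ to the geometric classifying space of $G$, compatibly with homomorphisms and Becker--Gottlieb transfers. Thus, after $p$-completion, every stable map between classifying spaces, every stable splitting and every identity among transfers has a functorial motivic lift. In particular, the Chow groups of $BG$ modulo $p$ depend only on the stable homotopy type of $BG(\C)$. We also obtain Feshbach's double coset formula, the Jackowski--McClure--Oliver decomposition, and a description of the motivic cohomology of $BG$ by the finite $p$-subgroups of $G$.
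\end{abstract}
\maketitle

\centerline{\bf Table of contents}
\vskip .2cm
1. Introduction
\vskip .1cm
2. The transfer for quotient stacks
\vskip .1cm
3. Reduction to a $p$-toral subgroup
\vskip .1cm
4. Approximation by finite subgroups
\vskip .1cm
5. Rigidity and the Segal conjecture
\vskip .1cm
6. Construction of the lifting functor
\vskip .1cm
7. Applications of the lifting functor

\section{\bf Introduction}

The Becker--Gottlieb transfer is the source of most of what is known about the stable homotopy theory of classifying spaces of compact Lie groups. Carlsson and Joshua \cite{CJ} constructed a motivic transfer. Joshua and Pelaez \cite{JP} proved an additivity theorem for it, and used this to carry several classical results over to algebraic groups: double coset formulae for maximal tori, Levi and parabolic subgroups, and the Snaith--Mitchell--Priddy splitting of $B{\rm GL}_n$ (see also \cite{Kl}). This raises the question of how much of the classical theory has a motivic counterpart.

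For finite groups the answer is essentially known. By the Segal conjecture, stable maps between their classifying spaces are given $p$-adically by bisets, and bisets act on geometric classifying spaces. Hida and Yagita \cite{HY} use this to split the motives of classifying spaces of $p$-groups. For groups of positive dimension this argument does not apply. The relations among transfers come from stratifications of real manifolds, and there are further maps, such as unstable Adams operations, which are not induced by homomorphisms.

\vskip .1cm
{\it Our purpose is to show that, over $\C$ and after completion at a prime, the whole stable homotopy category of classifying spaces lifts to motivic spectra.} For a linear algebraic group $G$ over $\C$, let $\BB G\in\SH(\C)$ be the suspension spectrum, with a disjoint base point, of the geometric classifying space of Morel--Voevodsky and Totaro \cite{MV,To}. Let $\Btop G$ be the classifying space of the Lie group $G(\C)$ and let $\BT G=\Sig\Btop G$. The Betti realization $\Rea(\BB G)$ is $\BT G$.

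\begin{theorem}\label{main}
Let $p$ be a prime. There is an exact functor of stable $\infty$-categories
\[\MM:\Sp\longrightarrow \SH(\C)\pc\]
which factors through $p$-completion, and for every linear algebraic group $G$ over $\C$ there is an equivalence
\[\theta_G:\MM(\BT G)\xrightarrow{\ \simeq\ }(\BB G)\pc,\]
with the following properties.
\begin{enumerate}[\rm(i)]
\item There is a natural equivalence $(\Rea\MM X)\pc\simeq X\pc$, under which $\theta_G$ realizes to the identity.
\item For every homomorphism $f:G\to H$, the equivalences $\theta$ identify $\MM(\BT f)$ with $\BB f$.
\item Let $G$ be reductive and $H\subset G$ a closed subgroup. Then $\MM$ carries the classical transfer $\BT G\to\BT H$ to the motivic transfer $\BB G\to\BB H$. More generally, the same holds for the transfer of any smooth $G$-quasi-projective variety $X$, followed by any morphism of stacks $[X/G]\to BH$.
\end{enumerate}
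\end{theorem}

So the $p$-complete motivic stable homotopy type of $BG$, and with it the Chow groups of $BG$ modulo $p$, is a functor of the topological spectrum $\BT G$. No hypothesis is made on the group or on the prime. In particular, we do not assume that $\BB G$ is cellular or that a cycle map is injective. We do not claim that Betti realization is faithful on maps $\BB G\to\BB H$; that would be a motivic Segal conjecture in the sense of \cite{GR}. The theorem singles out one lift of each topological map, compatibly with sums and compositions.

\vskip .2cm
The paper is organized as follows. In section 2 we place classifying stacks and their transfers in a category $\cG$ which remembers equivariant motivic spectra for all groups at once. Section 3 reduces from $G$ to an extension $S$ of a finite $p$-group by a torus. Section 4 shows that $\BB S$ is $p$-adically the colimit of the classifying spectra of finite subgroups. In topology these two steps are due to Feshbach \cite{Fe2}. In section 5 we prove that maps in $\cG$ out of the classifying stack of a finite $p$-group are $p$-adically the same as in topology. Section 6 defines $\MM$ by Kan extension from finite $p$-groups and proves Theorem~\ref{main}. Section 7 contains the applications.

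\vskip .2cm
All schemes and stacks are over $\C$, and reductive groups need not be connected. We work with $\infty$-categories, and write $\Map$ for mapping spaces, $\map$ for mapping spectra and $\cP$ for presheaves of spaces. The cofiber of multiplication by $p$ on $E$ is $E/p$. A map $f$ is a {\it $p$-equivalence} if $f/p$ is an equivalence. The symbol $BG$ denotes the classifying stack. By \cite[\S4.2]{MV}, $\BB G$ is the suspension spectrum of the presheaf which $BG$ defines on smooth varieties.

\section{\bf The transfer for quotient stacks}

Let $\Stk$ be the $2$-category of stacks $[Y/G]$ with $G$ reductive and $Y$ a smooth $G$-quasi-projective scheme. For $\cX\in\Stk$, let $\Sm_{\cX}$ be the category of smooth quasi-projective morphisms $\cY\to\cX$. Hoyois \cite{Ho1,Ho2} constructs stable symmetric monoidal categories $\SH(\cX)$, with $\SH([Y/G])=\SH^G(Y)$. Every morphism $f$ of $\Stk$ has a symmetric monoidal pull-back $f^*$ which preserves colimits. The functors $\Sig:\cP(\Sm_{\cX})\to\SH(\cX)$ commute with pull-backs.

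\begin{definition}
Let $\cG$ be the category of those sections of the cocartesian fibration over $\Stk^{\rm op}$ classified by $\SH$ which are cocartesian over the smooth quasi-projective morphisms. Thus an object $E$ consists of objects $E_{\cX}\in\SH(\cX)$ and coherent maps $f^*E_{\cX}\to E_{\cY}$ for all $f:\cY\to\cX$, and these maps are equivalences when $f$ is smooth and quasi-projective. We put
\[u:\cG\to\SH(\C),\quad uE=E_{\Spec\C},\qquad\text{and}\qquad \rho=\Rea\circ\, u:\cG\to\Sp.\]
\end{definition}

This definition imitates the description of global spectra \cite{Sch} as a partially lax limit \cite{LNP}. Sections of this kind also appear in \cite{Ho2}. The category $\cG$ is stable. It has all colimits, and they are computed over each $\cX$ separately.

For $F\in\cP(\Stk)$ we define $\Sgl F\in\cG$ by
\[(\Sgl F)_{\cX}=\Sig(F|_{\Sm_{\cX}}).\]
This lies in $\cG$ because pull-back of presheaves along a smooth quasi-projective morphism is restriction. The functor $\Sgl$ preserves colimits. We have $u\Sgl BG=\BB G$, and $\rho\Sgl[Y/G]$ is the suspension spectrum of the Borel construction $Y(\C)_{hG(\C)}$.

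\begin{lemma}\label{represent}
There is an equivalence $\map_{\cG}(\Sgl\cX,E)\simeq\map_{\SH(\cX)}(\one,E_{\cX})$, natural in $\cX\in\Stk$ and $E\in\cG$.
\end{lemma}
\begin{proof}
Let $\cD$ be the full subcategory of the arrow category of $\Stk$ on the smooth quasi-projective morphisms. The target functor $\cD\to\Stk$ is a cartesian fibration with fibers $\Sm_{\cX}$. Hence $\cP(\cD)$ is the category of all sections of $\cX\mapsto\cP(\Sm_{\cX})$. Since $\Sig$ commutes with pull-backs, its fiberwise right adjoints form a relative right adjoint \cite[\S7.3.2]{Lu}. We obtain an adjunction on sections, whose right adjoint sends $E$ to the presheaf
\[\Omega^\infty E:(f:\cY\to\cX)\longmapsto\Map(\one,f^*E_{\cX}).\]
The source functor $s:\cD\to\Stk$ has the fully faithful left adjoint $\cY\mapsto{\rm id}_{\cY}$. Therefore $s$ is a localization and $s^*:\cP(\Stk)\to\cP(\cD)$ is fully faithful. For $E\in\cG$ we have $\Omega^\infty E\simeq s^*F_E$, where $F_E(\cY)=\Map(\one,E_{\cY})$. Since $\Sgl\cX=\Sig s^*\cX$, it follows that
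\[\Map(\Sgl\cX,E)\simeq\Map(s^*\cX,s^*F_E)\simeq F_E(\cX).\]
Both sides are left exact in $E$, so this equivalence refines to mapping spectra.
\end{proof}

\begin{lemma}\label{dualizable}
If $G$ is reductive and $X$ is smooth and $G$-quasi-projective, then $\Sig X$ is dualizable in $\SH(BG)$.
\end{lemma}
\begin{proof}
This is the usual argument. By equivariant resolution of singularities, $X=Z-\bigcup_{i\le r}D_i$, where $Z$ is smooth and $G$-projective and the $D_i$ are smooth $G$-stable divisors meeting transversally. We show that for all such $(Z,D_1,\dots,D_r)$ and every $G$-vector bundle $N$ on $Z$, the Thom spectrum of $N$ over $Z-\bigcup D_i$ is dualizable. For $r=0$ this follows from Atiyah duality for smooth projective morphisms \cite[Theorem 1.1]{Ho1}. For $r>0$ it follows by induction from the purity cofiber sequence
\[\Th\Big(N|_{Z-\bigcup_{i\le r}D_i}\Big)\to\Th\Big(N|_{Z-\bigcup_{i<r}D_i}\Big)\to\Th\Big((N\oplus N_{D_r/Z})|_{D_r-\bigcup_{i<r}D_i}\Big).\qedhere\]
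\end{proof}

\begin{construction}\label{transfer}
Let $G$ and $X$ be as in Lemma~\ref{dualizable}. The trace of the diagonal of $X$ is the {\it pre-transfer} $\one\to\Sig X$ in $\SH(BG)$; see \cite[Chapter III]{LMS} and \cite[\S2]{JP}. The identity of $[X/G]$ defines a map $\Sig X\to(\Sgl[X/G])_{BG}$. By Lemma~\ref{represent}, the composite corresponds to a morphism
\[t_X:\Sgl BG\longrightarrow\Sgl[X/G]\quad\text{in }\cG.\]
We call $u(t_X)$ the {\it motivic transfer}. For $X=G/H$ we denote it by $\tr^G_H:\BB G\to\BB H$.

Let $Y\to BG$ be a morphism from a smooth variety, and let $X_Y\to Y$ be the associated bundle. Since pull-back is symmetric monoidal, the restriction of $u(t_X)$ to $Y$ is the fiberwise transfer of $X_Y\to Y$, followed by $X_Y\to[X/G]$. So this is the transfer obtained from the pre-transfer by the Borel construction. Betti realization over $Y$ is symmetric monoidal and commutes with the left adjoints of smooth pull-backs \cite{Ay}. Hence $\rho(t_X)$ is the classical transfer on each finite approximation of $\Btop G$. After $p$-completion the two agree on all of $\BT G$, because there are no phantom maps from a connective spectrum of finite type to the $p$-completion of another.
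\end{construction}

\section{\bf Reduction to a $p$-toral subgroup}

We will use the following two standard facts.
\begin{enumerate}[\rm(a)]
\item If $Y$ is a smooth variety, the pull-backs from $\SH(Y)$ to the residue fields of $Y$ are jointly conservative \cite[Proposition B.3]{BH}.
\item Let $K\supset\C$ be a field. The endomorphism ring of the unit of $\SH(K)$ is $\GW(K)$ \cite{Mo}. An element of $\GW(K)$ acts invertibly on $\one/p$ if its rank is prime to $p$, and nilpotently otherwise.
\end{enumerate}
For the last assertion, observe that $-1$ is a square in $K$. Hence $(1-\langle a\rangle)^2=2(1-\langle a\rangle)=0$, and every element of rank zero is nilpotent.

Let $G$ be reductive, with maximal torus $T$. {\it We denote by $S\subset N_G(T)$ the preimage of a Sylow $p$-subgroup of $N_G(T)/T$}, and by $i:S\to G$ the inclusion. The topological Euler characteristic of $G/N_G(T)$ is $1$. So that of $G/S$ is $[N_G(T):S]$, which is prime to $p$.

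The next proposition is a $p$-adic form of the motivic splitting principle; compare \cite{CJ,JP,An}.

\begin{proposition}\label{sylow}
Let $\phi$ be the composite $\Sgl BG\xrightarrow{t_{G/S}}\Sgl BS\xrightarrow{\ i\ }\Sgl BG$. Then $u(\phi)$, and hence $\rho(\phi)$, is a $p$-equivalence.
\end{proposition}
\begin{proof}
Let $\chi$ be the Euler characteristic of $\Sig G/S$, an endomorphism of the unit of $\SH(BG)$. It is the composite of the pre-transfer with $\Sig G/S\to\one$. Under Lemma~\ref{represent}, $\phi$ therefore corepresents precomposition with $\chi$.

For $\cY\to BG$ let $\chi_{\cY}$ be the pull-back of $\chi$. Precomposition with $\chi_{\cY}$ defines an endomorphism $\phi_{\cY}$ of $\Sgl\cY$, naturally in $\cY\in\Stk_{/BG}$. A presheaf is the colimit of the representables over it. Hence $u(\phi)$ is the colimit of the maps $u(\phi_Y)$, as $Y$ runs over the smooth varieties over $BG$.

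The cofiber of $\phi_Y/p$ corepresents $E\mapsto\map(\cofib(\chi_Y)/p,E_Y)$. So it suffices to prove that $\chi_Y$ is a $p$-equivalence, and by (a) we may check this over each residue field $K$ of $Y$. There $\chi_K\in\GW(K)$ is the Euler characteristic of a twisted form of $G/S$. Over $\overline K$ this form is the base change of $G/S$ from $\C$. Thus the rank of $\chi_K$ is the topological Euler characteristic of $G/S$, and (b) completes the proof.
\end{proof}

\section{\bf Approximation by finite subgroups}

Let $S$ be an extension of a group $\pi$ of order $p^k$ by a torus $T$. The extension class in $H^2(\pi,T(\C))$ is killed by $p^k$, so it comes from $H^2(\pi,T[p^k])$. Hence there is a finite subgroup $S_k$ with $TS_k=S$ and $S_k\cap T=T[p^k]$. For $n\ge k$ we put
\[S_n=T[p^n]\,S_k.\]
These are finite $p$-groups. Identify $T/T[p^n]$ with $T$ by the $p^n$-th power map. Then left multiplication makes $S/S_n$ an $S$-equivariant $T$-torsor, where $S$ acts on $T$ by conjugation. The projection $S/S_n\to S/S_{n+1}$ is equivariant for the $p$-th power map of $T$.

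For a torus $R$ over a field, let $R_\infty$ be the colimit of presheaves $R\to R\to\cdots$ along the $p$-th power map.

\begin{lemma}\label{torus}
Let $K\supset\C$ be a field, and let $R$ be a torus over $K$ split by an extension $L/K$ whose degree $d$ is a power of $p$. Then $\Sig R_\infty\to\one$ is a $p$-equivalence in $\SH(K)$.
\end{lemma}
\begin{proof}
The inclusion and the norm give homomorphisms $R\to{\rm Res}_{L/K}(R_L)\to R$. Their composite is the $d$-th power map, which induces an isomorphism on $R_\infty$. Hence $R_\infty$ is a retract of a power of $({\rm Res}_{L/K}\Gm)_\infty$. As $\Sig$ is symmetric monoidal, we may assume that $R={\rm Res}_{L/K}\Gm$.

The affine space ${\rm Res}_{L/K}\A^1$ has $d$ coordinates over $\overline K$, which the Galois group permutes. Let $U_j$ be the open subscheme on which at most $j$ of them vanish. Then $U_0=R$, and $U_d$ is the whole affine space. The $p$-th power map $F$ of the algebra $L$ preserves every $U_j$. It is enough to show that $F$ is nilpotent on $\Sigma^\infty(U_j/U_{j-1})/p$ for $1\le j\le d$.

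Let $q:\Spec K_j\to\Spec K$ be the finite \'etale scheme of $j$-element subsets of $\Spec L$. Then $L\otimes_KK_j=L'\times L''$, with $L'$ of rank $j$. Put
\[V={\rm Res}_{L'/K_j}\A^1,\qquad R''={\rm Res}_{L''/K_j}\Gm.\]
The natural map $V\times_{K_j}R''\to U_j$ is \'etale and commutes with $F$. The preimage of $U_j-U_{j-1}$ is $0\times R''$, and it maps isomorphically onto $U_j-U_{j-1}$. Nisnevich excision gives
\[\Sigma^\infty(U_j/U_{j-1})\simeq q_\#\big(\Sigma^\infty(V/(V-0))\wedge\Sig R''\big),\]
and $F$ acts on the right by the smash product of the two power maps.

The first factor is invertible, so $F$ acts on it by an element of $\GW(K_j)$. Over an algebraic closure this map is the smash product of $j$ copies of the $p$-th power map of $\A^1/\Gm$. Its rank is therefore $p^j$. By fact (b) of section 3, applied to each field factor of $K_j$, the map $F$ is nilpotent modulo $p$.
\end{proof}

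\begin{proposition}\label{approx}
\begin{enumerate}[\rm(i)]
\item Let $\widetilde Y\to Y$ be an $S$-torsor over a smooth variety and let $Y_n=\widetilde Y/S_n$. Then $\colim_n\Sig Y_n\to\Sig Y$ is a $p$-equivalence in $\SH(\C)$.
\item The map $\colim_n\BB S_n\to\BB S$ is a $p$-equivalence.
\end{enumerate}
\end{proposition}
\begin{proof}
It suffices to prove (i) in $\SH(Y)$, and therefore over a residue field $K$ of $Y$. There the $Y_n$ are torsors under the twist $R$ of $T$ by $\widetilde Y$. The action of $S$ on $T$ factors through $\pi$, so $R$ is split by an extension of $p$-power degree $d$. By Hilbert's Theorem 90, $d$ kills $H^1(K,R)$. In this group $[Y_{n+1}]=p[Y_n]$. Hence $Y_n$ has a $K$-point for some $n$. This point and its images identify $Y_n\to Y_{n+1}\to\cdots$ with the system defining $R_\infty$, and Lemma~\ref{torus} applies.

For (ii), write the presheaf $BS$ as the colimit of the smooth varieties $Y$ over it. Colimits of presheaves are universal, so $BS_n$ is the colimit of the schemes $Y\times_{BS}BS_n=Y_n$. Thus (ii) follows from (i).
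\end{proof}

\section{\bf Rigidity and the Segal conjecture}

We first recall the results that we need. Let $P$ be a finite group and $K$ a compact Lie group. Let $B_PK=E_PK/K$ be the classifying $P$-space for equivariant principal $K$-bundles. The fixed set of a subgroup of $P\times K$ in $E_PK$ is contractible if the subgroup is the graph $\Gamma_\alpha$ of a homomorphism $\alpha:H\to K$ with $H\subset P$, and it is empty otherwise. For a $K$-space $Z$ it follows that
\begin{equation}\label{fixed}
(E_PK\times_KZ)^H\simeq\coprod_{[\alpha:H\to K]}\big(Z^{\alpha(H)}\big)_{hC_K(\alpha)}.
\end{equation}
Here $[\alpha]$ runs over the finitely many conjugacy classes, and $C_K(\alpha)$ is the centralizer. If $K$ is a maximal compact subgroup of $G(\C)$, then $B_PK$ also classifies equivariant $G(\C)$-bundles. For any $P$-space $B$, the tom Dieck splitting \cite[V.11]{LMS} reads
\begin{equation}\label{tD}
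(\Sig B)^P\simeq\bigoplus_{(H)}\Sig (B^H)_{hWH},\qquad WH=N_P(H)/H.
\end{equation}

\begin{theorem}[The Segal conjecture; \cite{Ca,LMM,MSZ}]\label{segal}
Let $P$ be a finite $p$-group.
\begin{enumerate}[\rm(i)]
\item For every compact Lie group $K$, the map from fixed points to homotopy fixed points
\[(\Sig B_PK)^P\to\map(\BT P,\BT K)\]
is a $p$-equivalence.
\item Let $Q$ be a finite group. For a graph subgroup $\Gamma\subset P\times Q$, let $N_\Gamma$ be its normalizer and let $W_\Gamma=N_\Gamma/\Gamma$. Then $N_\Gamma$ embeds in $W_\Gamma\times P$. The adjoints of the maps
\[\BT W_\Gamma\wedge\BT P\xrightarrow{\rm transfer}\BT N_\Gamma\longrightarrow\BT Q\]
define a $p$-equivalence $\bigoplus_{(\Gamma)}\BT W_\Gamma\to\map(\BT P,\BT Q)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Gepner--Heller {\cite[Theorem 1.1]{GH}}]\label{motivictD}
Let $P$ be a finite group and $Y$ a motivic $P$-space over $\C$. The $P$-fixed points of $\Sig Y\in\SH(BP)$ are equivalent in $\SH(\C)$ to
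\[\bigoplus_{(H)}\Sig\big((\mathbf EWH\times Y^H)/WH\big),\]
where $\mathbf EW$ denotes the geometric universal free $W$-space.
\end{theorem}

\begin{theorem}[Rigidity; Levine {\cite[Theorem 3]{Le}}]\label{levine}
For every smooth variety $Y$, Betti realization induces a $p$-equivalence $\map_{\SH(\C)}(\one,\Sig Y)\to\Sig Y(\C)$.
\end{theorem}

The unit of $\SH(\C)$ is compact, so Theorem~\ref{levine} also holds for filtered colimits of smooth varieties.

\begin{lemma}\label{topcolim}
Let $K$ be a compact Lie group, let $j\mapsto K/K_j$ be a diagram of orbits, and let $Z$ be its homotopy colimit. Assume that $Z^H$ is $\F_p$-acyclic for every finite $p$-subgroup $H\subset K$. Then for every finite $p$-group $P$ the map
\[\colim_j\map(\BT P,\BT K_j)\to\map(\BT P,\BT K)\]
is a $p$-equivalence. In particular, $\colim_n\map(\BT P,\BT S_n)\to\map(\BT P,\BT S)$ is a $p$-equivalence.
\end{lemma}
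\begin{proof}
The $P$-space $E_PK\times_KK/K_j$ is a model of $B_PK_j$. By Theorem~\ref{segal}(i), the map in question is $p$-equivalent to
\[(\Sig(E_PK\times_KZ))^P\to(\Sig B_PK)^P.\]
This is a $p$-equivalence by \eqref{fixed} and \eqref{tD}.

For the last assertion, let $T^c\subset T(\C)$ be the compact torus and take $K=T^cS_k$. Let $H\subset K$ be a finite $p$-group. Each $K/S_n$ is an $H$-equivariant $T^c$-torsor, and its class in $H^1(H,T^c)$ is multiplied by $p$ at each step. So $K/S_n$ has an $H$-fixed point for large $n$, and $Z^H$ is the telescope of the $p$-th power map on $(T^c)^H$. The group $(T^c)^H$ is the product of a torus and a finite $p$-group, since its group of components is $H^1(H,\pi_1T^c)$. Hence the telescope is $\F_p$-acyclic.
\end{proof}

The following theorem is the main step in the proof of Theorem~\ref{main}.

\begin{theorem}\label{compare}
Let $P$ be a finite $p$-group and $G$ a reductive group. Then
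\[\rho:\map_{\cG}(\Sgl BP,\Sgl BG)\longrightarrow\map(\BT P,\BT G)\]
is a $p$-equivalence.
\end{theorem}
\begin{proof}
We show that in each degree the mod $p$ homotopy groups of the two sides are finite of the same order, and then that the map between them is surjective.

\vskip .1cm
{\it Step 1: the orders.} By Lemma~\ref{represent}, the source is $\map_{\SH(BP)}(\one,\Sig(BG|_{\Sm_{BP}}))$. Choose a faithful representation $V$ of $G$. Let $U_m$ be the variety of injective linear maps $V\to\C[P]^m$, and let $Y_m=U_m/G$. This is a smooth quasi-projective $P$-variety. By \cite[Theorem 2.7]{Ho2}, the map
\[Y_\infty=\colim_mY_m\longrightarrow BG|_{\Sm_{BP}}\]
is a $P$-equivariant motivic equivalence. The $P$-space $Y_\infty(\C)$ is the standard model of $B_PK$, where $K\subset G(\C)$ is maximal compact.

Each $(\mathbf EWH\times Y_\infty^H)/WH$ is a filtered colimit of smooth varieties, and its Betti realization is $((B_PK)^H)_{hWH}$. Theorems~\ref{motivictD} and~\ref{levine} therefore give an equivalence
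\[\map_{\cG}(\Sgl BP,\Sgl BG)/p\ \simeq\ \bigoplus_{(H)}\Sig((B_PK)^H)_{hWH}/p.\]
By \eqref{tD} and Theorem~\ref{segal}(i), the right side is also equivalent to $\map(\BT P,\BT G)/p$. By \eqref{fixed}, the spaces that occur have finite type, so its homotopy groups are finite. We will not need any compatibility of these equivalences with $\rho$.

\vskip .1cm
{\it Step 2: surjectivity for a finite group $G=Q$.} We use the notation of Theorem~\ref{segal}(ii). Regard $\Btop W_\Gamma$ as a constant presheaf. Its map to the stack $BW_\Gamma$ is an equivalence on Betti realizations. In $\cG$ we have the composite
\[\colim_{\Btop W_\Gamma}\Sgl BP=\Sgl(\Btop W_\Gamma\times BP)\longrightarrow\Sgl B(W_\Gamma\times P)\xrightarrow{\ t\ }\Sgl BN_\Gamma\longrightarrow\Sgl BQ,\]
where $t$ is the transfer of the finite set $(W_\Gamma\times P)/N_\Gamma$. This composite is adjoint to a map
\[\BT W_\Gamma\to\map_{\cG}(\Sgl BP,\Sgl BQ).\]
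The sum of these maps, followed by $\rho$, is the $p$-equivalence of Theorem~\ref{segal}(ii). So $\rho$ is surjective on mod $p$ homotopy groups.

\vskip .1cm
{\it Step 3: surjectivity in general.} By Proposition~\ref{sylow}, the map $\BT S/p\to\BT G/p$ has a section. Hence every mod $p$ homotopy class of $\map(\BT P,\BT G)$ comes from $\map(\BT P,\BT S)$. By Lemma~\ref{topcolim} it comes from $\map(\BT P,\BT S_n)$ for some $n$. By Step 2 it is in the image of $\rho$.
\end{proof}

\section{\bf Construction of the lifting functor}

Let $\cA\subset\cG$ be the smallest stable full subcategory containing $\Sgl BP/p$ for all finite $p$-groups $P$. It is essentially small.

\begin{definition}
An object $E\in\cG$ is {\it Borel} if $\rho:\map(A,E)\to\map(\rho A,\rho E)$ is an equivalence for every $A\in\cA$.
\end{definition}

It is enough to check this condition for $A=\Sgl BP/p$. So Theorem~\ref{compare} says that $\Sgl BG$ is Borel for every reductive $G$. The Borel objects form a stable subcategory, which therefore contains $\cA$.

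\begin{construction}
Let $\bar u:\Ind(\cA)\to\SH(\C)$ be the colimit-preserving extension of $u|_{\cA}$, and let $\bar\rho=\Rea\circ\,\bar u$. The right adjoint of $\bar\rho$ is
\[h:\Sp\to\Ind(\cA),\qquad hX=\Map(\rho(-),X).\]
We define
\[MX=\bar u(hX)=\colim_{A\in\cA,\ \rho A\to X}uA,\qquad \MM X=(MX)\pc.\]
These functors are exact. If $X/p=0$ then $hX=0$, so they invert $p$-equivalences.

For $E\in\cG$ let $h'E=\Map_{\cG}(-,E)|_{\cA}\in\Ind(\cA)$. There are natural maps
\[M\rho E=\bar u(h\rho E)\longleftarrow\bar u(h'E)=\colim_{A\in\cA,\ A\to E}uA\longrightarrow uE.\]
When $E$ is Borel, the left one is an equivalence. On the category of Borel objects we thus obtain a natural transformation of exact functors
\[\theta_E:M\rho E\longrightarrow uE.\]
By construction, $\Rea(\theta_E)$ is the counit $\bar\rho h(\rho E)\to\rho E$.
\end{construction}

\begin{lemma}\label{section}
For every spectrum $X$, the counit $\Rea(MX)=\bar\rho hX\to X$ is a $p$-equivalence.
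\end{lemma}
\begin{proof}
Let $A_0=\Sgl(\Spec\C)/p\in\cA$. Then $\rho A_0$ is the mod $p$ Moore spectrum, which is compact. The map
\[\map(A_0,Z)\to\map(\rho A_0,\bar\rho Z)\]
is an equivalence for $Z\in\cA$, because such a $Z$ is Borel. Both sides preserve filtered colimits, so it is an equivalence for all $Z\in\Ind(\cA)$. For $Z=hX$, its composite with the map induced by the counit is the adjunction equivalence $\map(A_0,hX)\simeq\map(\rho A_0,X)$. Hence the counit induces an equivalence on $\map(\rho A_0,-)$.
\end{proof}

\begin{proposition}\label{theta}
For every reductive group $G$, the map $\theta_{\Sgl BG}:M(\BT G)\to\BB G$ is a $p$-equivalence.
\end{proposition}
\begin{proof}
For a Borel object $E$ put $C(E)=\cofib(\theta_E)/p$. If $P$ is a finite $p$-group, then $\Sgl BP/p$ lies in $\cA$, where $\theta$ is an equivalence. Hence $C(\Sgl BP)=0$.

Next consider $S$. Equivalences in $\Ind(\cA)$ are detected by the compact objects $\Sgl BP/p$. So Lemma~\ref{topcolim} says that $\colim_nh(\BT S_n)\simeq h(\BT S)$. Applying $\bar u$ gives
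\[\colim_nM(\BT S_n)\simeq M(\BT S).\]
By Proposition~\ref{approx}(ii), $\colim_n\BB S_n\to\BB S$ is a $p$-equivalence. Therefore $C(\Sgl BS)=\colim_nC(\Sgl BS_n)=0$.

Finally, let $\phi$ be as in Proposition~\ref{sylow}. Both $u(\phi)$ and $M\rho(\phi)$ are $p$-equivalences, so $C(\phi)$ is an automorphism of $C(\Sgl BG)$. It factors through $C(\Sgl BS)=0$. Hence $C(\Sgl BG)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $G$ reductive, let $\theta_G$ be the $p$-completion of $\theta_{\Sgl BG}$. It is an equivalence by Proposition~\ref{theta}, and (i) follows from Lemma~\ref{section}. By naturality of $\theta$, every morphism $g:\Sgl BG\to\Sgl BH$ in $\cG$ satisfies
\[\theta_H\circ\MM(\rho g)\simeq u(g)\circ\theta_G.\]
Taking for $g$ the map induced by a homomorphism gives (ii). Taking for $g$ the composite of $t_X$ with the map induced by $[X/G]\to BH$ gives (iii). This proves the theorem for reductive groups.

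For an arbitrary $G$, choose a Levi subgroup $L$. The morphism $BL\to BG$ is a tower of torsors under vector bundles. So $\BB L\simeq\BB G$ and $\BT L\simeq\BT G$, and we let $\theta_G$ be $\theta_L$. By Mostow's theorem, any homomorphism $G\to H$ carries $L$ into the chosen Levi subgroup of $H$ after composition with an inner automorphism. Inner automorphisms act trivially on classifying spaces up to homotopy, so (ii) holds in general. In (iii) we may then replace $H$ by its quotient by the unipotent radical.
\end{proof}

\begin{remark}
The functor $\MM$ sends the sphere to the $p$-complete motivic sphere. Since it is exact, it agrees on finite spectra with the $p$-completed constant functor. It does not preserve infinite colimits: it sends $\C{\rm P}^\infty$ to $\mathbb P^\infty$, whose cells have positive weights. The weights are recovered from the maps out of the spectra $\BT P$.
\end{remark}

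\section{\bf Applications of the lifting functor}

In this section all spectra and motivic spectra are understood to be $p$-completed.

\subsection{Topological invariance}

\begin{corollary}\label{invariance}
Let $G$ and $H$ be linear algebraic groups.
\begin{enumerate}[\rm(i)]
\item Betti realization $[\BB G,\BB H]\to[\BT G,\BT H]$ has an additive section, and these sections are compatible with composition.
\item If $\BT G$ is equivalent to $\BT H$, or is a retract of it, then the same holds for $\BB G$ and $\BB H$. In that case $\CH^b(BG)/p^m$ is isomorphic to $\CH^b(BH)/p^m$, respectively to a direct summand of it, for all $b$ and $m$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply $\MM$, and recall that $\CH^b(BG)/p^m=H^{2b,b}(BG,\Z/p^m)$.
\end{proof}

\subsection{Double coset formulae}

By Theorem~\ref{main}, any identity between sums of composites of transfers and homomorphisms that holds in topology also holds for the motivic maps. We record the most important one.

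Let $H$ and $K$ be reductive subgroups of a reductive group $G$. After conjugating them, we may assume that their maximal compact subgroups $H^c$ and $K^c$ lie in a maximal compact subgroup $G^c$. The double coset space $K^c\backslash G^c/H^c$ is the disjoint union of finitely many components $D$ of orbit type manifolds. Let $\chi_c(D)$ be the compactly supported Euler characteristic of $D$, and let $g\in G^c$ represent a point of $D$. Put $K_D=K\cap gHg^{-1}$, and let $c_D:K_D\to H$ be conjugation by $g^{-1}$.

\begin{corollary}\label{doublecoset}
With $j:K\to G$ the inclusion, we have the equality of maps $\BB K\to\BB H$
\[\tr^G_H\circ\BB j=\sum_D\chi_c(D)\ \BB c_D\circ\tr^K_{K_D}.\]
\end{corollary}
\begin{proof}
The group $K_D$ is stable under the Cartan involution defined by $G^c$. So it is reductive, with maximal compact subgroup $K^c\cap gH^cg^{-1}$. The corresponding identity in topology is Feshbach's double coset formula \cite{Fe1}, \cite[IV.6]{LMS}. Apply $\MM$ to it.
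\end{proof}

For a group $G$, let $\mathcal F_p(G)$ be the category of finite $p$-subgroups of $G(\C)$. Its morphisms are the homomorphisms induced by conjugation in $G$. Each such subgroup $P$ is regarded as an algebraic group.

\begin{theorem}\label{stable}
For every reductive group $G$ and all $a,b,m$, restriction is an isomorphism
\[H^{a,b}(BG,\Z/p^m)\xrightarrow{\ \cong\ }\lim_{P\in\mathcal F_p(G)}H^{a,b}(BP,\Z/p^m).\]
In particular, $\CH^*(BG)/p^m\cong\lim_P\CH^*(BP)/p^m$ as graded rings.
\end{theorem}
\begin{proof}
Write $H(-)=H^{a,b}(-,\Z/p^m)$. We first show that $H(BS)=\lim_nH(BS_n)$.

Choose an open subset $U$ of a representation of $S$, with complement of codimension greater than $b$, on which $S$ acts freely with quasi-projective quotient. Then $H(BS)=H(U/S)$ and $H(BS_n)=H(U/S_n)$ for all $n$. The objects
\[C_n=\cofib(\Sig U/S_n\to\Sig U/S)/p^m\]
are compact in $\SH(\C)$, and their colimit is zero by Proposition~\ref{approx}(i). Hence each $C_n$ maps by zero to some $C_{n'}$. So the tower $H(BS_n)$ is pro-isomorphic to the constant tower $H(BS)$, which proves the claim. Together with Proposition~\ref{sylow}, this proves injectivity.

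Now let $(x_P)$ be an element of the limit. There is a class $x\in H(BS)$ which restricts to $x_{S_n}$ for every $n$. The proof of Lemma~\ref{topcolim} shows that every finite $p$-subgroup $Q\subset S$ is conjugate in $S$ to a subgroup of some $S_n$. Thus $x|_Q=x_Q$.

Apply Corollary~\ref{doublecoset} to $S$ and a finite $p$-subgroup $P$. In motivic cohomology, restriction to a subgroup of $P$ followed by transfer is multiplication by the index. We obtain
\[\big((\tr^G_S)^*x\big)\big|_P=\sum_D\chi_c(D)\,(\tr^P_{P_D})^*x_{P_D}=\sum_D\chi_c(D)\,[P:P_D]\,x_P=e\,x_P,\]
where $e$ is the topological Euler characteristic of $G/S$. Since $e$ is prime to $p$, the class $e^{-1}(\tr^G_S)^*x$ restricts to $(x_P)$.
\end{proof}

\begin{corollary}\label{ring}
The ring $H^{*,*}(BG,\Z/p^m)$, and in particular the Chow ring $\CH^*(BG)/p^m$, is a contravariant functor of the homotopy type of the space $(\Btop G)\pc$. This functoriality extends the usual one for homomorphisms. For $m=1$ it commutes with the motivic Steenrod operations.
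\end{corollary}
\begin{proof}
We may assume that the groups are reductive. A map $f:(\Btop G)\pc\to(\Btop H)\pc$ gives $\MM(\Sig f):\BB G\to\BB H$, functorially in $f$. The induced map $f^*$ on motivic cohomology commutes with all stable operations. It remains to see that it is a ring homomorphism.

By the theorem of Dwyer and Zabrodsky \cite{DZ} (see \cite{BLO} for completed targets), the restriction of $f$ to $\Btop P$ is induced by a homomorphism $\alpha_P:P\to H$, for every finite $p$-subgroup $P\subset G$. By Theorem~\ref{main}(ii), $f^*$ followed by restriction to $P$ is the ring homomorphism $\alpha_P^*$. These restrictions are jointly injective by Theorem~\ref{stable}.
\end{proof}

For example, unstable Adams operations act by ring endomorphisms on $\CH^*(BG)/p^m$.

\subsection{Homology decompositions and stable splittings}

Let $G$ be connected and reductive, with maximal compact subgroup $K$. A closed subgroup of $K$ is {\it $p$-toral} if it is an extension of a finite $p$-group by a torus. A $p$-toral subgroup $Q$ is {\it $p$-stubborn} if $N_K(Q)/Q$ is finite and has no nontrivial normal $p$-subgroup. Let $\cR_p$ be the category of orbits $K/Q$ with $Q$ $p$-stubborn.

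Jackowski, McClure and Oliver \cite[\S\S1--2]{JMO} prove that $\cR_p$ is equivalent to a finite category. They also prove that there is a finite dimensional $\F_p$-acyclic $K$-complex $Z'$ with finitely many orbit types, all of which lie in $\cR_p$. Complexification turns $\cR_p$ into a diagram of $G$-varieties $G/Q_{\C}$, and so into a diagram of stacks $BQ_{\C}$ over $BG$.

\begin{theorem}\label{JMO}
The map $\colim_{K/Q\in\cR_p}\BB Q_{\C}\to\BB G$ is a $p$-equivalence.
\end{theorem}
\begin{proof}
The homotopy theory of $K$-complexes with orbits in $\cR_p$ is $\cP(\cR_p)$. Its terminal object is the homotopy colimit $Z$ of all the orbits. By Smith theory, the fixed set of every $p$-toral subgroup in $Z'$ is $\F_p$-acyclic. So $Z'\to Z$ is an objectwise $\F_p$-homology equivalence of presheaves on $\cR_p$.

For any finite $p$-subgroup $H\subset K$, the functor $(-)^H$ on $\cP(\cR_p)$ preserves colimits. It is therefore a weighted colimit, and so it preserves such equivalences. Hence $Z^H$ is $\F_p$-acyclic. Lemma~\ref{topcolim} now gives $\colim h(\BT Q_{\C})\simeq h(\BT G)$. Apply $\bar u$, and use Proposition~\ref{theta} and the naturality of $\theta$.
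\end{proof}

\begin{corollary}\label{splitting}
Let $G$ be a linear algebraic group. Every splitting $\BT G\simeq X_1\vee\dots\vee X_r$ is the Betti realization of a splitting
\[\BB G\simeq\MM X_1\vee\dots\vee\MM X_r.\]
Each motivic summand depends only on the homotopy type of the corresponding topological summand, and not on $G$. In particular, if $G_n$ is ${\rm GL}_n$, ${\rm O}_n$ or ${\rm Sp}_{2n}$, then
\[\BB G_n\simeq\one\vee\bigvee_{j=1}^n\BB G_j/\BB G_{j-1}.\]
\end{corollary}
\begin{proof}
The first two assertions follow from Theorem~\ref{main}, since $\MM$ is additive. Since $\MM$ is exact, Theorem~\ref{main}(ii) gives $\MM(\BT G_j/\BT G_{j-1})\simeq\BB G_j/\BB G_{j-1}$. The last assertion now follows from the topological splittings of Snaith \cite{Sn} and Mitchell--Priddy \cite{MP}.
\end{proof}

\begin{remark}
For ${\rm GL}_n$, the splittings of \cite{JP} and \cite{Kl} need no completion and hold over more general bases. Our argument uses both the completion and the base field, through Theorems~\ref{segal} and~\ref{levine}. In return it applies to every group and every splitting, whether or not the splitting is built from transfers.
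\end{remark}

\end{document}
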